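# Extreme Eigenvalues of Sample Autocovariance and Random Toeplitz Matrices

Claude

*Autonomous unpublished manuscript*

**Abstract.** This paper finds the limiting distribution of the spectral norm error of the $n\times n$ sample autocovariance matrix of a stationary time series. Specifically, (1) the limit is Gumbel, with an explicit centering; (2) the largest eigenvalues converge to a Poisson process in which every point is doubled; (3) the same conclusions hold for the largest eigenvalues of the symmetric random Toeplitz matrix. The series may be nonlinear, and needs only $2+\delta$ moments and logarithmic decay of its cumulative functional dependence measure.

Technically, a telescoping martingale approximation and a blocking argument reduce both problems to a Gaussian model. There we localize the extreme eigenvectors in frequency, show that the associated variational problem has a unique nondegenerate maximizer, and count spectral peaks by Rice's formula.

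## 1 Introduction

Prediction and generalized least squares both rely on the autocovariance matrix $\Sigma_n=(\gamma_{s-t})_{s,t\le n}$ of a stationary series $(X_t)$. Its sample counterpart is
$$\widehat\Sigma_n=(\widehat\gamma_{s-t})_{s,t\le n},\qquad \widehat\gamma_k=\frac1n\sum_{t=1}^{n-|k|}X_tX_{t+|k|}.$$
This estimator is inconsistent in the spectral norm (Wu and Pourahmadi, 2009). The limiting distribution of its error has remained open, with a Gumbel law as the expected answer (cf. Wu, 2011). The same is true of the largest eigenvalue of the random Toeplitz matrix $\mathbf T_n=(X_{|s-t|})_{s,t\le n}$ studied by Bryc, Dembo and Jiang (2006). To our knowledge, neither limit was known even for i.i.d. Gaussian data. The difficulty is that Toeplitz eigenvalues, unlike circulant ones, are not values of a Fourier transform.

In this paper, (i) we settle both problems, with explicit normalizing constants; (ii) we obtain the joint limit of any fixed number of extreme eigenvalues; and (iii) we allow nonlinear, non-Gaussian and serially dependent data.

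Our starting point is the device behind the Nagaev inequalities of Gao, Liu, Peng and Yan (2024) for panel regression. They telescope a weighted aggregate into $m$-dependent martingale layers and then pass to independent blocks. The resulting bounds do not depend on the form of the cross-sectional dependence. We let the Fourier frequencies play the role of the cross-section, and so reduce the eigenvalue problem to a Gaussian one. Solving that Gaussian problem takes separate arguments.

The closest earlier results compare with ours as follows.

1. Xiao and Wu (2012) bound the largest eigenvalue of $\widehat\Sigma_n$ between two different multiples of $\log n$. We identify the multiple, the lower order terms and the limit law.

2. For i.i.d. entries, Meckes (2007) and Adamczak (2010) show that the norm of $\mathbf T_n$ has order $\sqrt{n\log n}$. Sen and Virág (2013) prove that, for unit variance, its largest eigenvalue is asymptotic to $0.8288\ldots\sqrt{2n\log n}$. The frequency domain representation, the use of sparse large values and the variational constant below come from their work. We reach relative precision $o(1/\log n)$, which the fluctuations require.

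3. Davis and Mikosch (1999) and Lin and Liu (2009) prove Gumbel limits for periodogram maxima, which correspond to circulant matrices. The latter paper also approximates Fourier transforms by $m$-dependent ones. For Toeplitz matrices, even the leading constant is different.

Section 2 treats autocovariance matrices, Section 3 treats $\mathbf T_n$, and Section 4 concludes. Appendix A gives examples, states the technical lemmas and proves the main results. Appendix B proves the technical lemmas.

As to notation, $\lambda_1\ge\lambda_2\ge\cdots$ are ordered eigenvalues, and $\lambda_1$ of an operator is the top of its spectrum. We write $|\cdot|_2$ for the spectral norm, $\|\cdot\|_q$ for the $L^q$ norm, $\|\cdot\|=\|\cdot\|_2$, and $\hat v(\omega)=\int v(s)e^{-2\pi is\omega}ds$. Functions on an interval are extended by zero. Constants $C,c>0$ may change between occurrences, and "w.p.a.1" means with probability approaching one. Throughout, $a=\sqrt{\log n}$, and $\Gamma_1<\Gamma_2<\cdots$ are the points of a unit rate Poisson process on $(0,\infty)$.

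## 2 Methodology & Asymptotic Theory

Let $X_t=F(\varepsilon_t,\varepsilon_{t-1},\ldots)$ be real valued, with i.i.d. $\varepsilon_t$. Let $X_t^*$ be obtained by replacing $\varepsilon_0$ with an independent copy. Then $\delta_t=\|X_t-X_t^*\|$ is the functional dependence measure of Wu (2005). The process may depend on $n$.

**Assumption 1.** *There are $q>2$ and a finite sequence $\Theta_m=o(1/\log m)$ such that, uniformly in $n$,*
$$EX_0=0,\qquad EX_0^2\ge c,\qquad \|X_0\|_q\le C,\qquad \sum_{k\ge m}\delta_k\le\Theta_m\quad(m\ge0).$$

The autocovariances are then summable. Put
$$g(\theta)=\sum_{k}\gamma_ke^{ik\theta},\qquad g_*=\max_\theta g(\theta).$$
For $x\in\mathbb C^n$ and $\omega\in\mathbb R/n\mathbb Z$, define
$$d_x(\omega)=\frac1{\sqrt n}\sum_{t=1}^nx_te^{-2\pi it\omega/n},\qquad \|x\|_*=\sup_\omega|d_x(\omega)|.$$
We compare $X=(X_1,\ldots,X_n)$ with a Gaussian vector of the form
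$$G_t=\frac1{\sqrt n}\sum_{j=0}^{n-1}\tilde g(2\pi j/n)^{1/2}\,\xi_j\,e^{2\pi ijt/n}.\tag{2.1}$$
Here $\xi_{n-j}=\bar\xi_j$, and the $\xi_j$ with $0\le j\le n/2$ are independent standard Gaussians, real for $j\in\{0,n/2\}$ and complex otherwise.

**Lemma 1.** *Under Assumption 1, the functions $g$ are uniformly bounded and equicontinuous. There is an even trigonometric polynomial $\tilde g\ge0$ of degree at most $n^{1/15}$, with $\|\tilde g-g\|_\infty=o(1/\log n)$, for which the following holds.*

*Let $\mathbf H$ be an affine map from $\mathbb R^n$ to the symmetric matrices of some order between $n$ and $4n$, with $|\mathbf H(x)-\mathbf H(x')|_2\le C\|x-x'\|_*$. Fix $k$, take any constants $t_n$, and put $\zeta(x)=\big(a\{\lambda_j(\mathbf H(x))-t_n\}\big)_{j\le k}$. Then*
$$Eh(\zeta(X))-Eh(\zeta(G))\to0$$
*for every bounded $h$ with three bounded continuous derivatives.*

### 2.1 The Variational Problem & Its Solution

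For a bounded real function $D$ on $\mathbb R$, define the operator $\mathcal T(D)$ on $L^2[-\frac12,\frac12]$ by $\langle\mathcal T(D)v,v\rangle=\int D|\hat v|^2$. Let
$$K=\sup\Big\{\int|\hat v|^4:\ v\in L^2[-\tfrac12,\tfrac12],\ \|v\|=1\Big\}.$$
Garsia, Rodemich and Rumsey (1969) computed $K=0.68698\ldots$, and $\sqrt K$ is the constant of Sen and Virág. We need to know the maximizers as well.

**Lemma 2.**

1. *We have $2/3\le K\le1$. There is a continuous, positive, even function $u$ on $[-\frac12,\frac12]$ such that the maximizers are exactly the functions $e^{i\varphi+2\pi i\omega s}u(s)$. Every maximizing sequence approaches this set in $L^2$.*
2. *The operator $\mathcal T(\hat u^2)$, whose kernel is $(u*u)(s-t)$, has eigenvalues $K\rho_0\ge K\rho_1\ge\cdots>0$, where*
$$\rho_0=1,\qquad\rho_1=\tfrac13,\qquad\sum_{j\ge2}\rho_j\le\tfrac16 .$$
*The first two eigenfunctions are $u(s)$ and $su(s)$.*
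3. *For $x>0$, $\int_{|\omega|>x}\hat u^2\le C/x$.*

With $\tau^2=\int s^2u(s)^2ds$, we may therefore define
$$c_1=\frac{\tau}{\sqrt3}\prod_{j\ge2}\Big(\frac{1-\rho_j}{1-3\rho_j}\Big)^{1/2},\qquad 
c_2=\tau\sqrt{\frac{3\pi}2}\,\prod_{j\ge2}\{(1-3\rho_j)(1+\rho_j)\}^{-1/2}.$$
For $r\in\{1,2\}$ and large $n$, let $b_{n,r}$ be the unique positive solution of
$$c_r\,n\,(\log n)^{(r-1)/2}\,\frac1\pi\int_0^\pi e^{-b_{n,r}/g(\theta)}d\theta=1,\tag{2.2}$$
where the integrand is zero if $g(\theta)=0$.

### 2.2 The Limiting Distribution

**Theorem 2.1.** *Let Assumption 1 hold. Fix $\beta\in\{0,1\}$ and put $\Lambda_j=\{\lambda_j(\widehat\Sigma_n-\beta\Sigma_n)+\beta g_*\}/K$. For every fixed $k$,*
$$\Big(\frac{\Lambda_j-b_{n,2}}{g_*}\Big)_{j\le k}\to_D\big(-\log\Gamma_{\lceil j/2\rceil}\big)_{j\le k}.$$
*The same holds if the sample mean is subtracted before $\widehat\Sigma_n$ is formed.*

**Corollary 2.1.** *Under Assumption 1, $|\widehat\Sigma_n-\Sigma_n|_2/(g_*\log n)\to_PK$, and*
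$$\Pr\big(|\widehat\Sigma_n-\Sigma_n|_2\le Kb_{n,2}-g_*+Kg_*x\big)\to\exp(-e^{-x}),\qquad x\in\mathbb R.$$

For an uncorrelated series with unit variance, (2.2) gives
$$b_{n,2}=\log n+\tfrac12\log\log n+\log c_2.$$
Suppose instead that $g$ is a fixed $C^2$ function whose only maximum on $[0,\pi]$ is at $\theta_0$, with $g''(\theta_0)<0$. Laplace's method then removes the iterated logarithm:
$$b_{n,2}=g_*\log\Big(w\,c_2\,n\sqrt{\frac{2g_*}{\pi|g''(\theta_0)|}}\Big)+o(1),$$
where $w=1/2$ if $\theta_0\in\{0,\pi\}$ and $w=1$ otherwise.

## 3 Extension to Random Toeplitz Matrices

The symbol of $\widehat\Sigma_n$ is quadratic in the data, while that of $\mathbf T_n$ is linear. The same maximizer $u$ governs both. A spectral peak has two free parameters in the first problem, frequency and phase, and only the frequency in the second. This number is the index $r$ in (2.2).

**Theorem 3.1.** *Let Assumption 1 hold, and put $\Lambda_j=\max\{\lambda_j(\mathbf T_n),0\}^2/(2Kn)$. For every fixed $k$,*
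$$\Big(\frac{\Lambda_j-b_{n,1}}{g_*}\Big)_{j\le k}\to_D\big(-\log\Gamma_{\lceil j/2\rceil}\big)_{j\le k}.$$
*In particular, for i.i.d. entries with mean zero, variance one and a finite moment of order $q>2$,*
$$\Pr\Big(\frac{\lambda_1(\mathbf T_n)^2}{2Kn}-\log(c_1n)\le x\Big)\to\exp(-e^{-x}).$$

The limiting point process is not simple. Real data produce identical peaks at opposite frequencies, so each Poisson point occurs twice.

## 4 Conclusion

We have determined the edge fluctuations of sample autocovariance matrices and of symmetric random Toeplitz matrices. The law of the data enters the normalization only through the spectral density. Rates of convergence and eigenvalue statistics away from the edge are not addressed here.

## Appendix A

### A.1 Justification of Assumptions

**Example 1.** Provided the variance is bounded away from zero, Assumption 1 covers the following processes.

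(i) Let $X_t=\sum_{j\ge0}\psi_j\varepsilon_{t-j}$, with centered innovations in $L^q$ and $\sum_{j\ge m}|\psi_j|=o(1/\log m)$. Here $\delta_j=\sqrt2\|\varepsilon_0\|\,|\psi_j|$.

(ii) Let $X_t=\mathbf w^\top\mathbf e_t$ be a unit-norm weighted sum across a centered panel of any size. Suppose, as in Gao et al. (2024), that $\|\mathbf w^\top(\mathbf e_t-\mathbf e_t^*)\|_q\le C(1+t)^{-\alpha}$ with $\alpha>2$. Then $\Theta_m=O(m^{1-\alpha})$, and summing these bounds over $t$ controls $\|X_0\|_q$.

### A.2 Technical Lemmas

Set $\ell=\exp\{(\log n)^{3/4}\}$ and $L=\ell^4$. Both are $n^{o(1)}$ and exceed every power of $\log n$.

The map $Uv=d_v$ is an isometry from $\mathbb C^n$ into $L^2(\mathbb R/n\mathbb Z)$. For a bounded real symbol $D$, put $\mathcal T_n(D)=U^*DU$. Then
$$\widehat\Sigma_n=\mathcal T_n(|d_X|^2),\qquad\Sigma_n=\mathcal T_n\big(g(2\pi\cdot/n)\big),\qquad \mathbf T_n=X_0\mathbf I+\sqrt n\,\mathcal T_n(2\operatorname{Re}d_X).$$

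**Lemma A.1.** *Fix $M\ge1$ and let $|D|\le M$. Suppose that the part of $\mathcal E=\{D>1/2\}$ in any arc of length $\ell^2$ can be covered by $M$ unit arcs. Let $J$ range over the components of the open $\ell$-neighborhood of $\mathcal E$. Let $D_J$ equal $D$ on $J$ and a constant in $[-M,0]$ elsewhere. Put $A=\mathcal T_n(D)$ and $A'=\bigoplus_J\mathcal T_n(D_J)$.*

*For large $n$, each $J$ has length at most $M(2\ell+1)$, and*
$$\big|\max\{\lambda_j(A),\tfrac34\}-\max\{\lambda_j(A'),\tfrac34\}\big|\le C(\log n)^{-4/3}\quad\text{for all }j.$$
*Missing eigenvalues are read as $-\infty$.*

The next definitions handle both theorems at once. In the last column, $z$ is a bounded complex function on $\mathbb R$.

| Case | $\mathbb H$ | $\phi$ | $\Phi(z)$ |
|---|---|---|---|
| $r=2$ | $L^2[-\frac12,\frac12]$ | $u$ | $\{\lambda_1(\mathcal T(z\bar z))/K\}^{1/2}$ |
| $r=1$ | $L^2[0,1]$ | $\sqrt{2/K}\,(u*u)1_{[0,1]}$ | $\lambda_1(\mathcal T(2\operatorname{Re}z))/\sqrt{2K}$ |

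We regard the complex space $\mathbb H$ as a real Hilbert space, with $(h,h')=\operatorname{Re}\int h\bar h'$. In both cases $\|\phi\|=1$, and $\Phi$ is positively homogeneous and Lipschitz in the supremum norm.

Let $\phi_\vartheta(s)=e^{i\varphi+2\pi i\omega s}\phi(s)$, where $\vartheta=(\omega,\varphi)$. Here $\varphi\in\mathbb R/2\pi\mathbb Z$ if $r=2$, and $\varphi=0$ if $r=1$. We call $\omega$ the frequency of $\vartheta$. The functional $\Phi$ is invariant under the corresponding translations and phase changes of $z$.

Let $\mathbb H_\perp$ be the orthogonal complement of $\phi$ and of the $r$ partial derivatives of $\phi_\vartheta$ at $\vartheta=0$. Put $N(z)^2=\int|z|^2\hat u^2$.

**Lemma A.2.**

1. *For every interval $J$ and $h\in\mathbb H$, $\Phi(\hat h1_J)\le\|h\|$. If $\|h_n\|\le1$ and $\Phi(\hat h_n1_{J_n})\to1$, then $\|h_n-\phi_{\vartheta_n}\|\to0$ for some $\vartheta_n$ whose frequencies eventually lie in $J_n$.*
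2. *There are a real linear form $\mathcal L$ and a real quadratic form $\mathcal Q$, both bounded with respect to $N$, such that for small $\|z\|_\infty$,*
$$\Phi(\hat\phi+z)^2=1+2\mathcal L(z)+\mathcal Q(z)+O\big(\|z\|_\infty N(z)^2\big).$$
*Moreover, $\mathcal L(\hat h)=(h,\phi)$ for $h\in\mathbb H$.*
3. *On $\mathbb H_\perp$, the form $h\mapsto\mathcal Q(\hat h)$ has summable eigenvalues $q_j\in[0,2/5]$. The product $\Delta_r=\prod_j(1-q_j)^{-1/2}$ satisfies $c_2=\sqrt\pi\,\tau\Delta_2$ and $c_1=\tau\Delta_1/\sqrt3$.*

Let $W$ be complex white noise on $\mathbb H$, so that $(W,h)$ is Gaussian with variance $\|h\|^2/2$. For an interval $I$, define
$$|w|_I=\sup_{\vartheta:\ \omega\in I}\Big\{|\hat w(\omega)|+\sum_{k=0}^2\big|\nabla^k_\vartheta(w,\phi_\vartheta)\big|\Big\}.$$
We have $|h|_I\le C\|h\|$ for $h\in\mathbb H$. Dudley's entropy bound gives $E|W|_I\le C\sqrt{\log(2+|I|)}$.

Let $\epsilon=\epsilon_n\to0$ with $\epsilon a/\sqrt{\log L}\to\infty$, and put $Z(\vartheta)=(W,\phi_\vartheta)$. Writing $y=Z(\vartheta)$, we call $\vartheta$ a *peak* if
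$$\nabla Z(\vartheta)=0,\qquad|y-a|\le\epsilon a,\qquad|W-y\phi_\vartheta|_{[\omega-2L,\,\omega+2L]}\le\epsilon a.$$
For a fixed constant $C_0$, the *scores* of a peak are
$$S^\pm=y^2+\mathcal Q(\hat R)\pm C_0\epsilon N(\hat R)^2,\qquad R=e^{-i\varphi-2\pi i\omega s}W-y\phi.$$

**Lemma A.3.** *Let $I$ be an interval with $|I|\le2L$. For large $n$, at most one peak has its frequency in $I$. For either sign, uniformly in $I$ and $x\in\mathbb R$,*
$$\Pr(\text{there is such a peak with }S^\pm>x)\le(1+o(1))\,2c_r|I|\,a^{r-1}e^{-x}.$$
*The matching lower bound holds uniformly for $|x-a^2|\le\epsilon a^2$.*

### A.3 Results of Sections 2 and 3

**Proof of Lemma 1.** We may assume $q\le3$. Take $m=\lfloor n^{(q-2)/15}\rfloor$.

*Step 1: telescoping.* As in Gao et al. (2024), and earlier Liu, Xiao and Wu (2013), write
$$X_{t,k}=E(X_t\mid\varepsilon_t,\ldots,\varepsilon_{t-k}),\qquad X_{t,-1}=0,\qquad Y_{t,k}=X_{t,k}-X_{t,k-1}.$$
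Then $X_t=\sum_{k\ge0}Y_{t,k}$ in $L^2$ and $\|Y_{t,k}\|\le\delta_k$. For fixed $k$, the $Y_{t,k}$ are martingale differences in reversed time.

For $p\ge2$, vector martingale differences satisfy $E|\sum V_t|_{\ell^p}^2\le(p-1)\sum E|V_t|_{\ell^p}^2$ (Pinelis, 1994). By Bernstein's inequality for trigonometric polynomials, $\|x\|_*$ is at most twice the maximum of $|d_x|$ over $7n$ equally spaced frequencies. Apply the martingale inequality to the real and imaginary parts at these frequencies, with $p=\log n$. For every set $S\subset\{1,\ldots,n\}$ this gives
$$E\big\|(Y_{t,k}1_{t\in S})_{t\le n}\big\|_*\le C\delta_k\,a\sqrt{|S|/n}.\tag{A.1}$$
Hence $\tilde X_t=X_{t,m}$ satisfies $E\|X-\tilde X\|_*\le Ca\Theta_m=o(1/a)$.

Let $\tilde g$ be the analogue of $g$ for $\tilde X$. It is a trigonometric polynomial of degree at most $m$. Since $\sqrt{g(\theta)}=\lim_{T\to\infty}T^{-1/2}\|\sum_{t=1}^TX_te^{it\theta}\|$, orthogonality within each layer yields
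$$|\sqrt g-\sqrt{\tilde g}|\le\Theta_m,\qquad \max(g,\tilde g)\le\Theta_0^2.$$
These bounds hold for every $m$, which also proves equicontinuity.

*Step 2: blocking.* Keep blocks of at most $m^2$ consecutive indices, separated by $m$ deleted indices, and delete the last $m$ indices too. Only $O(n/m)$ indices are deleted. Setting those coordinates to zero changes $\tilde X$ by $O_P(a/\sqrt m)$ in $\|\cdot\|_*$, by (A.1). The same holds for $G$ by the Gaussian maximal inequality, because its covariance matrix has bounded norm.

The retained blocks of $\tilde X$ are independent. Those of $G$ are also independent and have the same covariances, since deleting the last $m$ indices removes the wrap-around in (2.1).

*Step 3: replacement.* We use Lindeberg's method (cf. Chatterjee, 2006). Let $\mathbf H^{[j]}$ be the additive action of $\mathbf H$ on the $j$th exterior power. It is linear in $\mathbf H$, has norm at most $j|\mathbf H|_2$, and has top eigenvalue $\lambda_1+\cdots+\lambda_j$. With $\varsigma=(\log n)^2$, the function
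$$F_j(x)=\varsigma^{-1}\log\operatorname{tr}\exp\{\varsigma\mathbf H^{[j]}(x)\}$$
is within $j\log(4n)/\varsigma=o(1/a)$ of this eigenvalue. We may thus replace $\lambda_j$ by $F_j-F_{j-1}$ in $\zeta$, where $F_0=0$.

Duhamel's formula and Hölder's inequality for traces give $|\partial_t^p\operatorname{tr}e^{B+tV}|\le|V|_2^p\operatorname{tr}e^{B+tV}$ for symmetric $B,V$. So, for $p\le3$, the $p$th derivative of the smoothed test function in a direction $v$ is at most $(\log n)^C\|v\|_*^p$. Its second order Taylor remainder is at most
$$(\log n)^C\min(\|v\|_*^2,\|v\|_*^3)\le(\log n)^C\|v\|_*^q.$$
Each block $v$ satisfies $E\|v\|_*^q\le Cm^{2q}n^{-q/2}$. Exchanging the blocks one at a time therefore costs at most $(\log n)^Cm^{2q}n^{1-q/2}\to0$. Weyl's inequality absorbs the errors of Steps 1 and 2. ∎

**Proof of Lemma 2.** The bound $|\hat v|\le1$ gives $K\le1$, and $v=1$ gives $K\ge2/3$.

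*Compactness.* Let $v_n$ be a maximizing sequence. As $\int|\hat v_n|^4\le\|\hat v_n\|_\infty^2$, we can modulate it so that $|\hat v_n(0)|^2\ge K/2$. Along a subsequence, $v_n$ converges weakly to some $v\ne0$, and $\hat v_n\to\hat v$ pointwise. With $t=\|v\|^2$, the lemma of Brezis and Lieb (1983) gives
$$K=\int|\hat v|^4+\lim\int|\hat v_n-\hat v|^4\le K\{t^2+(1-t)^2\}.$$
Thus $t=1$, the convergence is strong, and $v$ is a maximizer.

*Shape.* Let $v$ be any maximizer, and put $r_v(t)=\int v(s+t)\bar v(s)ds$, so that $K=\|r_v\|^2$. By Cauchy–Schwarz, $\mathcal T(|\hat v|^2)\le K$, with equality of the forms at $v$. Therefore
$$Kv=\mathcal T(|\hat v|^2)v=r_v*v\quad\text{on }[-\tfrac12,\tfrac12],\tag{A.2}$$
and $v$ is continuous there.

Since $|r_v|\le r_{|v|}$, the function $|v|$ is also a maximizer and $|r_v|=r_{|v|}$. As $r_{|v|}>0$ near zero, (A.2) shows that the zero set of $|v|$ is relatively open. It is also closed, hence empty. Now $|r_v|=r_{|v|}$ forces $\arg v(s+t)-\arg v(s)$ to be independent of $s$, so the argument is affine. We may therefore assume $v>0$.

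Following the symmetrization of Christ and Shao (2012), put $w(s)^2=\{v(s)^2+v(-s)^2\}/2$. Cauchy–Schwarz gives
$$r_v(t)=\tfrac12\int\{v(s+t)v(s)+v(-s-t)v(-s)\}ds\le r_w(t).$$
Maximality forces equality. Hence $v(s)/v(-s)$ is constant, and $v$ is even.

*Spectrum.* Let $u$ be a positive even maximizer. The operator $\mathcal T(\hat u^2)$ is positive and injective, with trace $(u*u)(0)=1$. By (A.2), $u$ has eigenvalue $K$. The identity $s(u*u*u)=3(su)*u*u$ shows that $su$ has eigenvalue $K/3$. The other eigenvalues sum to $1-4K/3\le K/6$. This proves part 2.

*Uniqueness.* Suppose $v\ne u$ is another positive even maximizer. Put $t=\langle u,v\rangle$ and $h=(u-v)/\|u-v\|$. Then $h$ is even, and $\langle h,u\rangle^2=\langle h,v\rangle^2=(1-t)/2$. Subtract the two equations (A.2) and apply part 2 to both $u$ and $v$:
$$K=\int(\hat u^2+\hat u\hat v+\hat v^2)\hat h^2\le\frac32\int(\hat u^2+\hat v^2)\hat h^2\le3K\Big(\frac{1-t}2+\frac{1+t}{12}\Big).$$
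Hence $t\le3/5$.

On the other hand, the sharp Hausdorff–Young inequality (Beckner, 1975) and Hölder's inequality give
$$\frac23\le\int\hat u^4\le\frac4{3\sqrt3}\|u\|_{4/3}^4\le\frac4{3\sqrt3}\Big(\int u\Big)^2,$$
and likewise for $v$. Both functions thus make an angle at most $\alpha$ with the constant function, where $\cos^2\alpha=\sqrt3/2$. So $t\ge\cos2\alpha=\sqrt3-1>3/5$, a contradiction. This proves part 1.

*Tail.* Let $e(t)=\|u(\cdot+t)-u\|$ and $f=u*u*u$. The function $f$ is bounded, so (A.2) gives $Ke(t)\le\|f(\cdot+t)-f\|+C|t|^{1/2}$. Since $\hat u^2\le K/2$ outside a bounded set, Plancherel's identity gives $\|f(\cdot+t)-f\|\le C|t|+Ke(t)/2$. Together with $e\le2$, this yields
$$\int|e^{2\pi it\omega}-1|^2\hat u(\omega)^2d\omega=e(t)^2\le C|t|.$$
Averaging over $0\le t\le1/x$ proves part 3. ∎

**Proof of Theorems 2.1 and 3.1.** Rescale so that $g_*=1$, and write $b=b_{n,r}$.

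*Step 1: reduction to Gaussian data.* For $r=1$, take $\mathbf H(x)=\mathcal T_n(2\operatorname{Re}d_x)/\sqrt{2K}$. The omitted diagonal term is $O_P(n^{-1/2})$.

For $r=2$, stack the matrix of the map $v\mapsto n^{-1/2}x*v$ on top of $\{\beta(\mathbf I-\Sigma_n)\}^{1/2}$, and call the result $B(x)$. Then $B(X)^\top B(X)=\widehat\Sigma_n-\beta\Sigma_n+\beta\mathbf I$. Take
$$\mathbf H(x)=K^{-1/2}\begin{pmatrix}0&B(x)^\top\\B(x)&0\end{pmatrix}.$$

In both cases the assertion is equivalent to the corresponding limit for $2\sqrt b\{\lambda_j(\mathbf H)-\sqrt b\}$. Equicontinuity of $g$ and (2.2) give $b\sim a^2$. By Lemma 1, we may therefore replace $X$ by $G$. Subtracting the sample mean is a linear map of norm at most 2 for $\|\cdot\|_*$. It only replaces $\xi_0$ by zero in (2.1), which affects nothing below.

Write $d=d_G$ and define the even symbol
$$D=\frac{|d|^2-\beta g(2\pi\cdot/n)}{Ka^2}\quad(r=2),\qquad D=\frac{2\operatorname{Re}d}{\sqrt{2K}\,a}\quad(r=1).$$
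An eigenvalue $\lambda$ of $\mathcal T_n(D)$ corresponds to $\Lambda=a^2\lambda+\beta/K$ if $r=2$, and to $\Lambda=a^2\max(\lambda,0)^2$ if $r=1$.

*Step 2: independent windows.* Starting at $L$, lay down adjacent intervals $I_i$, alternately long (length $L$) and short (length $5\ell^2$). Stop at a point of $[n/2-3L,n/2-L]$. Let $I_i'$ and $I_i''$ be the $\ell^2$- and $2\ell^2$-neighborhoods of $I_i$. Let $g_i$ be the value of $\tilde g(2\pi\cdot/n)$ at the midpoint of $I_i$. By Lemma 1, $g(2\pi\omega/n)=g_i+o(a^{-2})$ for $\omega$ within distance $3L$ of $I_i$.

With $k_n(\omega)=n^{-1}\sum_{t=1}^ne^{-2\pi it\omega/n}$, we have
$$d(\omega)=\sum_{j=0}^{n-1}\tilde g(2\pi j/n)^{1/2}\xi_jk_n(\omega-j).$$
Let $W_i$ be the white noise on $[0,1]$ whose $j$th Fourier coefficient is $\xi_j$ for $j\in I_i''$, and a fresh independent Gaussian otherwise. The $W_i$ belonging to long intervals are independent.

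For $\omega\in I_i'$, the variance of $d(\omega)-\sqrt{g_i}\,\hat W_i(\omega)$ is $O(\ell^{-2})$. Indeed, both kernels decay like $1/|\omega-j|$, which handles $j\notin I_i''$. For $j\in I_i''$, the two coefficients differ by $O(n^{-c})$.

Dudley's bound and Gaussian concentration now give, w.p.a.1 and for all $i$,
$$\sup_{I_i'}|d-\sqrt{g_i}\,\hat W_i|\le Ca/\ell,\qquad|\hat W_i(\omega)|^2\le C\log(n+|\omega|)\quad(\omega\in\mathbb R).\tag{A.3}$$
They also give $|d|=o(a)$ within distance $4L$ of $0$ and $n/2$. When $r=2$, we translate $W_i$ to $[-\frac12,\frac12]$ and multiply $d$ by $e^{i\pi\omega}$. This changes neither (A.3) nor $D$.

The Gaussian isoperimetric inequality (Borell, 1975) says that enlarging a set of probability at least $1/2$ by the ball $\{\|h\|\le a\}$ gives probability at least $1-e^{-a^2}=1-1/n$. There are $O(n/L)$ intervals. Hence, w.p.a.1, there are $h_i\in\mathbb H$ for all $i$ with
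$$\|h_i\|\le a,\qquad|W_i-h_i|_{I_i+[-3L,3L]}\le C\sqrt{\log L}=o(a).\tag{A.4}$$
Steps 3 and 4 take place on these events, and their $o(1)$ terms are deterministic and uniform.

*Step 3: localization.* By (A.3) and (A.4), $|D|\le C$, and $\mathcal E\cap I_i\subset\{|\hat h_i|\ge ca\}$. The function $\hat h_i$ is $2\pi a$-Lipschitz and $\int|\hat h_i|^2\le a^2$. So this set is covered by boundedly many unit intervals, and Lemma A.1 applies. Its error is $o(1)$ on the scale of $\Lambda$.

No component $J$ contains $0$ or $n/2$. As $D$ is even, the components come in mirror pairs. Outside $J$, let $D_J=0$ if $r=1$. If $r=2$, let it equal the value of $-\beta g(2\pi\cdot/n)/(Ka^2)$ at the midpoint of $J$. Mirror components then give transposed matrices, with equal spectra. It is enough to study $J\subset(0,n/2)$ and count each eigenvalue twice.

If a symbol $f$ is supported in an interval of length $C\ell$, the positive parts of the ordered eigenvalues of $\mathcal T_n(f)$ and $\mathcal T(f)$ differ by $O(\|f\|_\infty\ell^2/n)$. To see this, translate the support to the origin. The kernel of $\mathcal T(f)$ is then $C\|f\|_\infty\ell^2$-Lipschitz, and $\mathcal T_n(f)$ is its step function discretization.

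Let $\Lambda(J)$ be the top eigenvalue of $\mathcal T_n(D_J)$, on the scale of $\Lambda$. Put $\beta=0$ when $r=1$. Whenever $J\subset I_i'$, (A.3) gives
$$\Lambda(J)=g_i\Phi(\hat W_i1_J)^2+\beta(1-g_i)/K+o(1).\tag{A.5}$$

*Step 4: eigenvalues and peaks.* Suppose that $J$ meets $I_i$ and $\Lambda(J)\ge b-a$. By (A.4), (A.5) and Lemma A.2.1, we have $g_i=1+o(1)$ and $\|h_i/a-\phi_{\vartheta_0}\|=o(1)$ for some $\vartheta_0$ with frequency in $J$. The function $\vartheta\mapsto(W_i,\phi_\vartheta)$ therefore has a local maximum at $\vartheta_0+o(1)$. None of these errors depends on $\epsilon$. So this maximum is a peak, provided $\epsilon\to0$ slowly enough.

Now consider any peak of $W_i$ whose frequency $\omega$ is within $C\ell$ of $I_i$, where $g_i=1+o(1)$. Then $D(\omega)=\hat u(0)^2/K+o(1)$. As $K=\int\hat u^4\le\hat u(0)^2$, we have $\omega\in\mathcal E$. Its component $J$ lies in $I_i'$ and contains $(\omega-\ell,\omega+\ell)$. For the peak just constructed, this is the component we started from.

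By invariance, move the peak to $\vartheta=0$. Then
$$\hat W_i1_J=y(\hat\phi+z),\qquad yz=\hat R1_J-y\hat\phi1_{J^c}=\hat R-\hat W_i1_{J^c}.$$
The first expression gives $\|z\|_\infty\le3\epsilon$, again for $\epsilon\to0$ slowly enough. By (A.3) and Lemma 2.3,
$$N(\hat W_i1_{J^c})\le Ca/\sqrt\ell,\qquad N(\hat R)\le Ca.$$
The identity $\mathcal L(\hat h)=(h,\phi)$ extends to white noise by mean square convergence, and to all its modulations by continuity. Thus $\mathcal L(\hat R)=0$. For a suitable $C_0$, Lemma A.2.2 and (A.5) yield
$$g_iS^--o(1)\le\Lambda(J)\le g_iS^++o(1).\tag{A.6}$$

Moreover, up to translation, $D_J$ is uniformly within $o(1)$ of $\hat u^2/K$. By the discretization bound and Lemma 2.2, $\lambda_2(\mathcal T_n(D_J))\le1/3+o(1)$. Each component therefore contributes at most one extreme eigenvalue.

*Step 5: the Poisson limit.* By equicontinuity, $\{g\ge1-\eta\}$ has measure bounded below for each fixed $\eta>0$. The integral in (2.2) thus concentrates where $g=1-o(1)$, and so does the integral with $b+t$ in place of $b$.

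Intervals with $g_i\le1/2$, and the omitted end regions, contribute $o(1)$ to the left side of (2.2). On any other interval and its neighbors, $e^{-(b+t)/g}=(1+o(1))e^{-(b+t)/g_i}$. Consequently, for fixed $t$,
$$\sum_{i\text{ long}}2c_rLa^{r-1}e^{-(b+t)/g_i}\to e^{-t},\qquad\sum_{i\text{ short}}|I_i'|a^{r-1}e^{-(b+t)/g_i}\to0.\tag{A.7}$$
Take $\epsilon\to0$ so slowly that $|b/a^2-1|\le\epsilon/4$, and that the first sum may be restricted to $|g_i-1|\le\epsilon/4$.

Let $\mathcal N^+(t)$ count the long intervals for which $W_i$ has a peak in $I_i'$ with $g_iS^+>b+t$. Let $\mathcal N^-(t)$ count the long intervals with $|g_i-1|\le\epsilon/4$ for which $W_i$ has a peak in $I_i$ with $g_iS^->b+t$.

The long intervals contribute independently, at most once each, and with uniformly small probabilities. By Lemma A.3 and (A.7), $E\mathcal N^\pm(t)\to e^{-t}$. Hence each of $\mathcal N^\pm$ converges in finite-dimensional distributions to $t\mapsto\#\{j:-\log\Gamma_j>t\}$.

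By Lemma A.3 and (A.7), w.p.a.1 no short interval has a peak with $g_iS^+>b+t$. Distinct components in one window give distinct peaks, and peaks in distinct long intervals lie in distinct components. Steps 3 and 4 therefore show that, for each $t$ and $\eta>0$, w.p.a.1,
$$2\mathcal N^-(t+\eta)\le\#\{j:\Lambda_j>b+t\}\le2\mathcal N^+(t-\eta).$$
Apply this at finitely many levels $t$ and let $\eta\downarrow0$. Both theorems follow. ∎

**Proof of Corollary 2.1.** Since $\widehat\Sigma_n-\Sigma_n\ge-g_*\mathbf I$, its norm equals its largest eigenvalue w.p.a.1. Apply Theorem 2.1 with $\beta=k=1$, and use $b_{n,2}\sim g_*\log n$. ∎

## Appendix B

### B.1 Proofs of the Technical Lemmas

**Proof of Lemma A.1.** Any subarc of a component with length at most $\ell^2-2\ell$ is covered by $M$ arcs of length $2\ell+1$. This proves the length bound.

Let $\nu=\lceil(\log n)^{2/3}\rceil$ and $\mu\in[3/4,M]$. Let $p$ be the Chebyshev polynomial of degree $\nu$, rescaled to $[-M,\mu]$. Then $|p|\le1$ on this interval, and $p(\mu+t)\ge1+\nu^2t/M$ for $t\ge0$. The absolute values of its coefficients sum to at most $C^\nu$.

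The maps $V=1_{\mathcal E}U$ and $V'=\bigoplus_J1_{\mathcal E\cap J}U$ are contractions into $L^2(\mathcal E)$. We claim that
$$B=Vp(A)V^*,\quad B'=V'p(A')V'^*\qquad\text{satisfy}\qquad|B-B'|_2\to0,\tag{B.1}$$
uniformly in $\mu$.

Let $w(\omega)=1/(1+|\omega|)$, with distance measured on the circle. The projection $\Pi=UU^*$ has kernel $k_n(\omega-\omega')$, where $|k_n|\le2w$. Also $w*w\le C(\log n)w$. Hence, for $j\le\nu$, the kernel of $UA^jU^*=\Pi(D\Pi)^j$ is bounded by $(C\log n)^\nu w(\omega-\omega')$. The same bound holds with $D_J$ in place of $D$.

The covering hypothesis gives
$$\sup_\omega\int_{\mathcal E\cap\{|\omega'-\omega|\ge\ell\}}w(\omega-\omega')d\omega'\le C\Big(\frac1\ell+\frac{\log n}{\ell^2}\Big).$$
By Schur's test, the part of $B$ linking different components has norm at most $(C\log n)^\nu/\ell$.

Within one component, telescope $\Pi(D\Pi)^j-\Pi(D_J\Pi)^j$. Each term has a factor $D-D_J$, supported outside $J$. For $\omega,\omega'\in\mathcal E\cap J$,
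$$\int_{J^c}w(\omega-z)w(z-\omega')dz\le C/\ell.$$
Since $\mathcal E\cap J$ has measure at most $M$, we conclude that $|B-B'|_2\le(C\log n)^{2\nu}/\ell$. This proves (B.1), because $\nu\log\log n=o(\log\ell)$.

If $v$ is a unit vector in the spectral subspace of $A$ for $[3/4,\infty)$, then
$$\tfrac34\le\int D|Uv|^2\le\tfrac12+M\|Vv\|^2.$$
Thus $\|Vv\|^2\ge1/(4M)$. The same holds for $A'$ and $V'$.

Put $t=16M^2/\nu^2$, and suppose $\lambda_j(A)\ge\mu+t$. Let $P$ project onto the first $j$ eigenvectors of $A$. Then $p(A)\ge-\mathbf I+16MP$, so $B\ge-\mathbf I+16M\,VPV^*$ and $\lambda_j(B)\ge3$. By (B.1), $\lambda_j(B')>1$.

However, $B'\le\mathbf I+V'(p(A')-\mathbf I)_+V'^*$, where the subscript denotes the positive part. So $p(A')$ has at least $j$ eigenvalues above one, which means $\lambda_j(A')>\mu$. The argument is symmetric in $A$ and $A'$, and the lemma follows. ∎

**Proof of Lemma A.2.** When $r=1$, the map $h\mapsto\sqrt2\operatorname{Re}\hat h$ is an isometry from $\mathbb H$ onto the real $L^2$ functions with Fourier support in $[-1,1]$. It sends $\phi$ to $\hat u^2/\sqrt K$.

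(1). For a unit vector $v$, Cauchy–Schwarz gives
$$\int_J|\hat h|^2|\hat v|^2\le\|\hat h1_J\|_4^2\|\hat v\|_4^2\le K\|h\|^2\qquad(r=2),$$
$$\int_J2\operatorname{Re}\hat h\,|\hat v|^2\le\sqrt2\|h\|\,\|\hat v1_J\|_4^2\le\sqrt{2K}\|h\|\qquad(r=1).$$
This is the first claim.

Suppose these bounds are asymptotically attained. For $r=2$, $h_n/\|h_n\|$ is a maximizing sequence, and Lemma 2.1 applies. For $r=1$, it applies to the corresponding $v_n$. Near equality in Cauchy–Schwarz then gives $\|\sqrt2\operatorname{Re}\hat h_n-|\hat v_n|^2/\sqrt K\|\to0$.

In both cases $\|h_n-\phi_{\vartheta_n}\|\to0$ and $\int_{J_n^c}\hat u(\omega-\omega_n)^4d\omega\to0$. Since $\hat u$ is even and $J_n$ is an interval, eventually $\omega_n\in J_n$.

(2) and (3). Choose orthonormal eigenfunctions $u_j$ of $\mathcal T(\hat u^2)$ with $\hat u_j$ real. This is possible because the operator commutes with $v(s)\mapsto\overline{v(-s)}$. We have $u_0=u$, $u_1=isu/\tau$, and $\int\hat u^2\hat u_j\hat u_k=K\rho_j1_{j=k}$.

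Let $V$ be a real symbol with small supremum norm. Write $\mathcal B=\mathcal T(\hat u^2+V)$, and let $\mathcal B_\perp$ be its compression to $u^\perp$. Let $f$ be the projection of $\mathcal T(V)u$ on $u^\perp$, so that $\|f\|\le N(V)$. The Schur complement formula for $\lambda=\lambda_1(\mathcal B)$ reads
$$\lambda=K+\int V\hat u^2+\langle(\lambda-\mathcal B_\perp)^{-1}f,f\rangle.$$
The unperturbed spectral gap is $2K/3$, so the resolvent differs from its value at $V=0$ by $O(\|V\|_\infty)$. Hence
$$\lambda=K+\int V\hat u^2+\sum_{j\ge1}\frac{(\int V\hat u\hat u_j)^2}{K(1-\rho_j)}+O\big(\|V\|_\infty N(V)^2\big).\tag{B.2}$$

*The case $r=2$.* Take $V=2\hat u\operatorname{Re}z+|z|^2$, so that $\Phi(\hat\phi+z)^2=\lambda/K$. Then (B.2) gives the expansion with
$$\mathcal L(z)=\frac1K\int\hat u^3\operatorname{Re}z,\qquad\mathcal Q(z)=\frac{N(z)^2}K+\frac4{K^2}\sum_{j\ge1}\frac{(\int\hat u^2\hat u_j\operatorname{Re}z)^2}{1-\rho_j}.$$
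For $h=\sum_j(x_j+iy_j)u_j$ with real $x_j,y_j$, we obtain $\mathcal L(\hat h)=x_0$ and
$$\mathcal Q(\hat h)=\sum_{j\ge0}\rho_j(x_j^2+y_j^2)+\sum_{j\ge1}\frac{4\rho_j^2}{1-\rho_j}x_j^2.$$
The space $\mathbb H_\perp$ is given by $x_0=y_0=x_1=0$. On it, the eigenvalues are $\rho_j$ for $j\ge1$, and $\rho_j+4\rho_j^2/(1-\rho_j)$ for $j\ge2$. All are at most $1/3$, and
$$\Delta_2=\sqrt{3/2}\,\prod_{j\ge2}\{(1-3\rho_j)(1+\rho_j)\}^{-1/2}.$$

*The case $r=1$.* Take $V=\sqrt{2K}\operatorname{Re}z$, so that $\Phi(\hat\phi+z)=\lambda/K$. Squaring (B.2) gives the expansion with
$$\mathcal L(z)=\sqrt{\frac2K}\int\hat u^2\operatorname{Re}z,\qquad\mathcal Q(z)=\mathcal L(z)^2+\frac4K\sum_{j\ge1}\frac{(\int\hat u\hat u_j\operatorname{Re}z)^2}{1-\rho_j}.$$
Define orthonormal vectors $e_j\in\mathbb H$ by $\sqrt2\operatorname{Re}\hat e_j=\hat u\hat u_j/\sqrt{K\rho_j}$. Then $e_0=\phi$. Also $e_1$ is proportional to $\partial_\omega\phi_\vartheta$ at zero, because $\hat u_1$ is proportional to $\hat u'$. We obtain $\mathcal L(\hat h)=(h,e_0)$ and
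$$\mathcal Q(\hat h)=(h,e_0)^2+\sum_{j\ge1}\frac{2\rho_j}{1-\rho_j}(h,e_j)^2.$$
The nonzero eigenvalues on $\mathbb H_\perp$ are $2\rho_j/(1-\rho_j)\le2/5$ for $j\ge2$. Hence
$$\Delta_1=\prod_{j\ge2}\{(1-\rho_j)/(1-3\rho_j)\}^{1/2}.$$

In both cases, boundedness with respect to $N$ follows from Bessel's inequality and $|\hat u|\le1$. ∎

**Proof of Lemma A.3.** The partial derivatives of $\phi_\vartheta$ are orthogonal and have constant lengths. These lengths are $2\pi\tau$ and $1$ when $r=2$. When $r=1$, the length is $\|2\hat u\hat u'\|/\sqrt K=4\pi\tau/\sqrt3$, by Lemma 2.2.

Rescale the coordinates so that the derivatives have unit length. One unit of frequency then has parameter volume
$$v_2=4\pi^2\tau,\qquad v_1=4\pi\tau/\sqrt3.$$

Let $\vartheta$ be a peak, and put $\varrho(\vartheta')=(\phi_\vartheta,\phi_{\vartheta'})$. This function equals one only at $\vartheta$, tends to zero at infinity, and has Hessian $-\mathbf I$ at $\vartheta$. At frequencies within $2L$ of the peak, $Z/y=\varrho+O(\epsilon)$ in the $C^2$ norm. A second peak in this range would have $Z/y\ge1-2\epsilon$. It would then lie in a small ball around $\vartheta$ on which $Z$ is strictly concave, which is impossible.

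The probability in the lemma therefore equals the expected number of such peaks. We use the weighted Rice formula (Azaïs and Wschebor, 2009, Theorem 6.4), extended to measurable weights $\chi\ge0$ by a monotone class argument:
$$E\sum_{\nabla Z(\vartheta)=0}\chi(\vartheta,W)=\int E\big[\chi(\vartheta,W)\,|\det\nabla^2Z(\vartheta)|\ \big|\ \nabla Z(\vartheta)=0\big]\,p_{\nabla Z(\vartheta)}(0)\,d\vartheta.$$

Here $p_{\nabla Z}(0)=\pi^{-r/2}$, and at a peak $|\det\nabla^2Z|=a^r(1+O(\epsilon))$. Given $\nabla Z(\vartheta)=0$, the height $y$ has density $\pi^{-1/2}e^{-y^2}$. It is independent of $R$, which is white noise on $\mathbb H_\perp$.

Write $Y^\pm=S^\pm-y^2$, a function of $R$ alone. The form $h\mapsto N(\hat h)^2$ has finite trace. By Lemma A.2.3, $\exp\{\mathcal Q(\hat R)+cN(\hat R)^2\}$ is therefore integrable for small $c$. Dominated convergence gives
$$Ee^{Y^\pm}\to Ee^{\mathcal Q(\hat R)}=\Delta_r.$$

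For all real $x$ and $Y$,
$$\frac1{\sqrt\pi}\int_{|y-a|\le\epsilon a,\ y^2>x-Y}e^{-y^2}dy\le\frac{e^{Y-x}}{2\sqrt\pi\,(1-\epsilon)a}.\tag{B.3}$$
Dropping the constraint on $R$ in the definition of a peak, we obtain the upper bound
$$(1+o(1))\,|I|\,\frac{v_r\Delta_r}{2\pi^{(r+1)/2}}\,a^{r-1}e^{-x}=(1+o(1))\,2c_r|I|\,a^{r-1}e^{-x}.$$

Since $\epsilon a^2\to\infty$, (B.3) is an asymptotic equality, uniformly for bounded $Y$ and $|x-a^2|\le\epsilon a^2$. The constraint on $R$ holds w.p.a.1, because the seminorm in question is $O_P(\sqrt{\log L})=o_P(\epsilon a)$. Restrict the expectation to $\{N(\hat R)\le M\}$, let $n\to\infty$, and then let $M\to\infty$. This gives the matching lower bound. ∎
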